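\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\BP}{\mathsf{BP}}
\newcommand{\Ham}{\mathsf{Ham}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Rapid phase ordering on random regular graphs\\ throughout the low-temperature regime}
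\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ising Glauber dynamics on a random $d$-regular graph with $n$ vertices. For every $d\ge3$ and every inverse temperature $\beta$ above the critical value, we prove that from any sufficiently biased configuration the dynamics approaches the Gibbs measure conditioned on positive magnetization in time $O(\log n)$. For $\beta\ge\alpha/d$, with any fixed $\alpha>1$ and $d$ large, a bias of order $\min\{\beta,d^{-1/2}\}$ suffices. If also $\beta\le c_\alpha/\sqrt d$, no bias is needed: every initial configuration relaxes to a mixture of the two phases in time $O(\log n)$, and a uniformly random one relaxes to the Gibbs measure.

Logarithmic bounds were previously known for $\beta\ge C/d$ with $C$ a large constant \cite{LS26,PS26}. Near the critical point the best bound was $n^{1/2+o(1)}$, from the all-plus configuration \cite{GaS26}. From a uniformly random configuration it was subexponential \cite{GPY25}. Our main tool is a deterministic estimate showing that belief propagation on a random regular graph erodes every small set of defective messages.
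\end{abstract}

\tableofcontents

\section{Introduction}

Below its critical temperature the Ising model has a plus phase and a minus phase. Glauber dynamics needs a very long time to travel between them, so its worst-case mixing time says little about what one sees in a simulation. The theory of phase ordering \cite{Bray94} predicts that the system soon commits to one phase and then equilibrates inside it quickly. Nothing in this picture requires the temperature to be very low. One expects it to apply as soon as there are two phases.

Proofs are difficult because they must distinguish good initial states from bad ones, which most bounds on mixing times do not do. On the complete graph the problem reduces to a one-dimensional chain \cite{LLP10}. On regular trees, plus boundary conditions give a uniform log-Sobolev inequality at all temperatures \cite{MSW04}, and convergence from biased product measures was studied in \cite{CM06}. On lattices, the all-plus initialization was treated in \cite{GS22}, and strongly biased product initializations on $\mathbb Z^2$ in \cite{GhS26}.

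On the random $d$-regular graph the critical point is $\beta_c(d)=\tanh^{-1}(\frac1{d-1})$, and for $\beta<\beta_c(d)$ the continuous-time dynamics mixes in time $O(\log n)$ \cite{MS13}. Gheissari and Sinclair \cite{GS22} proved rapid relaxation within the plus phase from the all-plus state for large $\beta$. Gheissari, Sly and Sohn \cite{GSS25} allowed arbitrary biased initial states for $d\ge7$ and $\beta\gtrsim(\log d)/d$. Li and Sly \cite{LS26} and Paliy and Sohn \cite{PS26} then reached $\beta\ge C/d$ for a large constant $C$. Most recently, Galanis and \v Stefankovi\v c \cite{GaS26} covered all $d\ge3$ and $\beta>\beta_c(d)$, with a bound of $n^{3/2+o(1)}$ updates (continuous time $n^{1/2+o(1)}$) from the all-plus state. For the uniformly random initial state, Gheissari, Perkins and Yap \cite{GPY25} obtained a subexponential bound when $\beta<1/(8\sqrt{d-1})$.

Here we prove the $O(\log n)$ bound, from biased initial states, for all $d\ge3$ and all $\beta>\beta_c(d)$. For large $d$ and a range of low temperatures, we also prove it from every initial state.

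\subsection{Main results}

Let $G=(V,E)$ be a graph with $n$ vertices and let $\Omega=\{-1,+1\}^V$. The Ising measure is
\[
 \pi(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big),\qquad\sigma\in\Omega .
\]
In the Glauber dynamics, each spin is resampled at rate one from its conditional law given the others. We write $P_t(x,\cdot)$ for the law at time $t$ starting from $x$. Put $M(\sigma)=\sum_v\sigma_v$ and $m=M/n$, and let $\pi_\pm$ be $\pi$ conditioned on $\Omega^\pm=\{\pm m\ge0\}$. From now on $G$ is a uniformly random $d$-regular graph, $d$ and $\beta$ are fixed, and $n\to\infty$.

\begin{thm}\label{thm:main}
Let $d\ge3$ and $\beta>\beta_c(d)$. There are $\epsilon=\epsilon(d,\beta)\in(0,1)$ and $L=L(d,\beta)$ such that, with probability $1-o(1)$ over $G$, every $x\in\Omega$ with $m(x)\ge\epsilon$ satisfies
\[
 \TV\big(P_t(x,\cdot),\pi_+\big)\le n^{-10}\qquad\text{for all}\quad L\log n\le t\le e^{n/L}.
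\]
Moreover, for every $\alpha>1$ there are $K_\alpha,d_\alpha$ such that for $d\ge d_\alpha$ and $\beta\ge\alpha/d$ one may take $\epsilon=K_\alpha\min\{\beta,d^{-1/2}\}$.
\end{thm}

\begin{thm}\label{thm:any}
For every $\alpha>1$ there is $c_\alpha>0$ with the following property. Let $\alpha/d\le\beta\le c_\alpha/\sqrt d$. There is $L=L(d,\beta)$ such that, with probability $1-o(1)$ over $G$, for every $x\in\Omega$ there is $q_x\in[0,1]$ with
\[
 \TV\big(P_t(x,\cdot),\,q_x\pi_++(1-q_x)\pi_-\big)\le n^{-10}\qquad\text{for all}\quad L\log n\le t\le e^{n/L}.
\]
If the initial law is invariant under $x\mapsto-x$, for instance uniform, then the law at every time $t\ge L\log n$ is within $n^{-10}$ of $\pi$.
\end{thm}

\begin{remark}
Theorem~\ref{thm:main} contains the main theorem of \cite{LS26}. In terms of single-site updates, it lowers the Ising bound of \cite{GaS26} from $n^{3/2+o(1)}$ to $O(n\log n)$. Our bias has the same order as the bias $2\beta$ of \cite{PS26} in the range $C/d\le\beta\le1/(16\sqrt d)$ treated there. That paper also proves a modified log-Sobolev inequality, which we do not. For general $(d,\beta)$ our $\epsilon$ is close to $1$ and is not explicit. Theorem~\ref{thm:any} replaces the subexponential bound of \cite{GPY25} by $O(\log n)$ on part of their range: it omits $\beta_c<\beta<\alpha/d$, and $c_\alpha$ is small.
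\end{remark}

\subsection{Heuristics and proof overview}

All chains are run under the grand coupling, that is, with the same clocks and the same uniform variables. This coupling preserves the coordinatewise order. We write $X^x_t$ for the chain started from $x$, $X_t$ for the chain started from the all-plus state $\one$, and $Y_t$ for the chain started from $\pi_+$.

Close to $\beta_c$ a single update need not contract disagreements. What remains true is that the plus fixed point of belief propagation (BP) is stable. Hence, if the boundary of a large ball looks like the plus phase, the total influence of the boundary spins on the center is small. Mossel and Sly \cite{MS13} used the censoring inequality of Peres and Winkler \cite{PW13} to turn such a bound into rapid mixing at high temperature, where it holds for all boundary conditions. We follow their scheme, and there are three obstacles.

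First, the disagreements may themselves push the boundary condition out of the plus phase. We show that a small set cannot do so, because small subgraphs of $G$ are nearly forests: BP erodes every small set of defective messages at an exponential rate (Lemma~\ref{lem:erosion}).

Second, we need $\pi_+$ to look like the plus measure on the tree around \emph{every} vertex, with superpolynomially small error. Local weak convergence \cite{MMS12} concerns only most vertices. The erosion lemma lets us bound the expected number of defects by half of itself plus a tiny term (Proposition~\ref{prop:bad}).

Third, disagreements may gather in the rare regions where $Y_t$ is atypical. By hypercontractivity, such a region was either created against very long odds, or lay a constant time earlier inside a much rarer region of twice the radius. Iterating this gives a renewal inequality. The use of small-set sparsity, and of hypercontractivity on trees to control the environment of the disagreements, comes from \cite{LS26}.

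These three steps give the following statement, proved in Section~\ref{sec:bootstrap}. Here $\Ham$ is the Hamming distance. Each of the next three propositions holds with probability $1-o(1)$ over $G$.

\begin{proposition}\label{prop:A}
Let $d\ge3$ and $\beta>\beta_c(d)$. There are constants $L_0,\delta_*>0$ and an increasing set $\mathscr A\subseteq\Omega$ such that
\begin{enumerate}
\item[(1)] $\TV(P_t(x,\cdot),\pi_+)\le n^{-20}$ for all $x\in\mathscr A$ and $L_0\log n\le t\le e^{n/L_0}$;
\item[(2)] $\pi_+\big(\Ham(\sigma,\mathscr A^c)\le\delta_*n\big)=o(1)$.
\end{enumerate}
\end{proposition}

The next two are proved in Sections~\ref{sec:bias} and~\ref{sec:escape}.

\begin{proposition}\label{prop:B}
For $\alpha>1$ there are $K_\alpha,d_\alpha$ such that the following holds for $d\ge d_\alpha$ and $\beta\ge\alpha/d$. From every $x$ with $m(x)\ge K_\alpha\min\{\beta,d^{-1/2}\}$, the chain hits $\mathscr A$ by time $C(d,\beta)\log n$ with probability at least $1-n^{-20}$.
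\end{proposition}

\begin{proposition}\label{prop:C}
For $\alpha>1$ there is $c_\alpha>0$ such that the following holds for $\alpha/d\le\beta\le c_\alpha/\sqrt d$. From every $x$, the chain hits $\{|m|\ge K_\alpha\beta\}$ by time $C(d,\beta)\log n$ with probability at least $1-n^{-20}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\delta_*<1/2$. By Proposition~\ref{prop:A}(2), some $\sigma$ has $\Ham(\sigma,\mathscr A^c)>\delta_*n$. If $m(x)\ge1-2\delta_*$, the coordinatewise minimum $\sigma\wedge x$ is within distance $\delta_*n$ of $\sigma$, so it lies in $\mathscr A$. Since $\mathscr A$ is increasing, $x\in\mathscr A$. This proves the first assertion. The second follows, with error $2n^{-20}$, from Proposition~\ref{prop:B} and the strong Markov property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
The hypothesis forces $d\ge(\alpha/c_\alpha)^2$, which is at least $d_\alpha$ if $c_\alpha$ is small. Let $\tau$ be the hitting time in Proposition~\ref{prop:C} and put $q_x=\Pb(m(X^x_\tau)>0)$. Applying the previous proof, or its mirror image, at time $\tau$ gives the first claim with error $3n^{-20}$. For the second, note that $q_{-x}=1-q_x$, that $\frac12(\pi_++\pi_-)$ is exponentially close to $\pi$ by (G4) below, and that the distance to $\pi$ is nonincreasing in $t$.
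\end{proof}

\subsection{Notation}

The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$, $\beta$ and parameters that have already been fixed, and $n$ is always large. The ball $B(v,r)$ is regarded as an induced subgraph. It has at most $d^{r+1}$ vertices.

We write $\sigma^v$ for $\sigma$ flipped at $v$, and set $\nabla_vg=g(\sigma^v)-g(\sigma)$ and $\mathsf D_\mu(g)=\sum_v\mu[(\nabla_vg)^2]$. As usual $\Ent_\mu\phi=\mu[\phi\log\phi]-\mu[\phi]\log\mu[\phi]$. A vertex or a set of vertices as a subscript on $\Var$, $\Cov$ or $\Ent$ means that all other spins are conditioned on. The generator of $P_t$ is $\cL$, and its Dirichlet form is $\cE(g,g')=-\pi[g\cL g']=\sum_v\pi[\Cov_v(g,g')]$. The forms $\cE(g)=\cE(g,g)$ and $\mathsf D_\pi(g)$ agree up to constant factors. Finally, $P^\Lambda_t$ is the semigroup in which only the spins in $\Lambda$ are updated.

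\section{Preliminary results}

\subsection{Cavity fields on trees}

Put $b=d-1$, $\theta=\tanh\beta$, and for $h\in[-\infty,\infty]$ let
\begin{equation}\label{eq:f}
 f(h)=\tanh^{-1}(\theta\tanh h)=\frac12\int_{-\beta}^{\beta}\tanh(h+y)\,dy,\qquad F(h)=bf(h).
\end{equation}
On a rooted tree with external fields at the leaves, summing out the descendants of $u$ leaves the field $h_u=\sum_wf(h_w)$ at $u$, the sum being over the children of $u$. A leaf with fixed spin $\pm1$ has field $\pm\infty$. The function $f$ is odd and increasing, $|f|\le\beta$ and $f'\le\theta$. Therefore
\begin{equation}\label{eq:one}
 \text{changing the field at one node of depth $k\ge1$ moves the root field by at most }2\beta\theta^{k-1}.
\end{equation}
The function $F$ is strictly concave on $[0,\infty)$, and $F'(0)=b\theta>1$ as $\beta>\beta_c$. So $F$ has a unique positive fixed point $h_*$, we have $F'(h_*)<1$, and the iterates $F^k(h)$ tend to $h_*$ for all $h\in(0,\infty]$. Fix $a\in(0,h_*)$ with $F'(a)<1$, and put
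\[
 \kappa=F'(a)<1,\qquad\gamma=F(a)-a>0,\qquad m_*=\tanh(df(h_*)).
\]

Let $\mathbb T_r$ be the $b$-ary tree of depth $r$. Sample $\sigma$ from the Ising measure on $\mathbb T_r$ with field $a$ at each leaf. Let $\mathsf h_r$ be the root field obtained by fixing the leaves to their sampled spins, and put $p_r=\Pb(\mathsf h_r<a)$. Estimates like the next one appear in \cite{MSW04}.

\begin{lemma}\label{lem:tree}
For all large $r$ we have $p_r\le\exp(-e^{cr})$.
\end{lemma}
\begin{proof}
Since $\tanh\mathsf h_r$ is the conditional mean of the root spin, $\E\tanh\mathsf h_r=\tanh F^r(a)\to\tanh h_*$. Also $\mathsf h_r\le F^r(\infty)\to h_*$. Hence $p_r\to0$.

Fix $k$ with $2\beta\theta^{k-1}\le\gamma$. By \eqref{eq:one}, if $\mathsf h_{r+k}<a$ then at least two nodes of depth $k$ have fields below $a$. Given the spins of depth less than $k$, the subtrees rooted at depth $k$ are independent, and each has density at most $e^{2\beta}$ with respect to the measure on $\mathbb T_r$. Thus $Cp_{r+k}\le(Cp_r)^2$ with $C=b^{2k}e^{4\beta}$. Now iterate.
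\end{proof}

\subsection{Log-Sobolev estimates}

Martinelli, Sinclair and Weitz \cite[Theorem~1.2]{MSW04} proved that for every $b\ge2$ and every $\beta$, the Ising measure $\mu$ on $\mathbb T_r$ with plus boundary condition satisfies
\begin{equation}\label{eq:MSW}
 \Ent_\mu(g^2)\le C\,\mathsf D_\mu(g)\quad\text{for all }g,
\end{equation}
with $C$ independent of $r$. For a connected graph $H$ with degrees at most $d$ and at most one cycle, let $\mu_H$ be the Ising measure on $H$ with field $(d-\deg_Hv)f(h_*)$ at each $v$. Let $Q^H_t$ be its Glauber semigroup.

\begin{lemma}\label{lem:hyper}
There is $s=s(d,\beta)>0$ such that $\|Q^H_sg\|_{L^8(\mu_H)}\le\|g\|_{L^2(\mu_H)}$ for all such $H$ and all $g$.
\end{lemma}
\begin{proof}
Inequality \eqref{eq:MSW} passes to marginals and to their limits. Root a spanning tree $\mathsf T$ of $H$ at a leaf and embed it in $\mathbb T_r$, root to root. As $r\to\infty$, the marginal of $\mu$ on $\mathsf T$ tends to a measure that differs from $\mu_H$ in at most one edge and three bounded fields. By the Holley--Stroock perturbation lemma \cite{HS87}, $\mu_H$ satisfies \eqref{eq:MSW} with a uniform constant. Its flip rates are bounded below, so the claim follows from hypercontractivity \cite[Theorem~3.5]{DSC96}.
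\end{proof}

\subsection{Propagation, concentration and censoring}\label{sec:tools}

A self-avoiding path $(v_0,\dots,v_k)$, $k\ge0$, is \emph{active} in a time interval if $v_1,\dots,v_k$ ring in this order during the interval. For an interval of length $s$ this has probability at most $s^k/k!$. A disagreement between coupled chains at the end of the interval is joined by an active path to a disagreement at its beginning.

Suppose $(\zeta_v)_{v\in V}$ take values in $[-2,2]$, and that $\rho$ is a constant with the following property: for every set $W$ of vertices at mutual distances more than $\rho$, there is a $\sigma$-field given which $(\zeta_v)_{v\in W}$ are independent and centered. Splitting $V$ into at most $d^{\rho+1}$ such sets and applying Hoeffding's inequality to each gives, for fixed $\delta>0$,
\begin{equation}\label{eq:hoeff}
 \Pb\Big(\sum_v\zeta_v\ge\delta n\Big)\le e^{-cn}.
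\end{equation}

We use the censoring inequality \cite{PW13} in the following form. For increasing $\phi,g$ and $\Lambda\subseteq V$,
\begin{equation}\label{eq:censor}
 \pi[\phi\,P_Tg]\le\pi[\phi\,P^\Lambda_Tg].
\end{equation}
Indeed, the $t$-derivative of $\pi[(P_t\phi)(P^\Lambda_{T-t}g)]$ is $-\sum_{u\notin\Lambda}\pi[\Cov_u(P_t\phi,P^\Lambda_{T-t}g)]$. This is nonpositive because both functions are increasing.

\section{Structural results for random regular graphs}

\subsection{Typical graphs}

Let $\ell=\lfloor\frac1{20}\log_dn\rfloor$, and let $\mathbf A$ be the adjacency matrix of $G$. The following facts are known.

\begin{proposition}
For fixed $r,\eta>0$, each of the following holds with probability $1-o(1)$.
\begin{enumerate}
\item[(G1)] Every ball of radius $4\ell$ has at most one cycle. All but $\sqrt n$ balls of radius $r$ are trees.
\item[(G2)] For some $\delta=\delta(d,\eta)>0$, every subgraph with $k\le\delta n$ vertices has at most $(1+\eta)k$ edges.
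\item[(G3)] The matrix $\mathbf A_\perp=\mathbf A-\frac dn\one\one^{\top}$ has operator norm at most $2\sqrt d$.
\item[(G4)] $\pi\big(\big||m|-m_*\big|>\eta\big)\le e^{-cn}$ for some $c=c(d,\beta,\eta)>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (G1) see \cite[Lemma~2.1]{LuS10}, and recall that the expected number of cycles of each fixed length is bounded. Item (G2) is \cite[Theorem~4.16]{HLW06}, and (G3) follows from Friedman's theorem \cite{Fri08}.

We recall the argument for (G4). Let $q$ be a symmetric law on $\{\pm1\}^2$ with marginal $\bar q$. In the configuration model, the configurations with empirical edge law $q$ contribute at most $n^{O(1)}e^{n\Phi(q)}$ to the expected partition function, where
\[
 \Phi(q)=\frac d2\mathsf H(q)-(d-1)\mathsf H(\bar q)+\frac{\beta d}2\sum_{i,j}ij\,q(i,j)
\]
and $\mathsf H$ is the Shannon entropy. The maximizers of $\Phi$ are interior. Its critical points are $q_h(i,j)\propto e^{\beta ij+h(i+j)}$ with $h=F(h)$, and $q_h$ has magnetization $\tanh(df(h))$. The second derivative at $q_0$ in the direction $(i+j)/4$ is $(b\theta-1)/(1+\theta)>0$, so the only maximizers are $q_{\pm h_*}$. By \cite{DM10}, the logarithm of the partition function divided by $n$ converges in probability to the Bethe free energy $\Phi(q_{h_*})$. Markov's inequality now gives (G4).
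\end{proof}

We use these properties for finitely many $r$ and $\eta$, none depending on $n$. From now on we fix a graph that has them.

\subsection{Belief propagation erodes small sets}

An oriented edge $e=(u,v)$ has tail $u$ and head $v$. Its \emph{children} are the $b$ edges $(w,u)$ with $w\ne v$. Iterating gives a $b$-ary tree of descendants, which we count with multiplicity. Each oriented edge is a child of exactly $b$ edges. For a vector $h$ of values in $[-\infty,\infty]$ indexed by oriented edges, put
\[
 (\BP h)_e=\sum_{e'\text{ child of }e}f(h_{e'}).
\]

\begin{defn}
For $\sigma\in\Omega$ let $h^0_{(u,v)}(\sigma)=\sigma_u\cdot\infty$ and $h^k(\sigma)=\BP^kh^0(\sigma)$. An edge $e$ is \emph{$k$-bad} if $h^k_e(\sigma)<a$, and $N_k(\sigma)$ is the number of $k$-bad edges. An edge $e$ is \emph{regular} if its head and the tails of its descendants of depths $0,\dots,2\ell$ are all distinct.
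\end{defn}

\begin{lemma}\label{lem:regular}
For $k\le\ell$, at most two depth-$k$ descendants of any edge are not regular.
\end{lemma}
\begin{proof}
The depth-$k$ descendants of $(u,v)$ correspond to non-backtracking walks $v,u,u_1,\dots,u_k$. If $B(u,4\ell)$ is a tree, all are regular. Otherwise the ball is a cycle with trees attached. Once a walk takes a step away from the cycle it stays in one of these trees and keeps moving away, so the descendant is regular. At most two walks take no such step.
\end{proof}

\begin{lemma}[Erosion]\label{lem:erosion}
There are $\delta_0>0$, $C_0\ge1$ and $\lambda\in(0,1)$ such that, if $S=\{e:h_e<a\}$ has at most $\delta_0n$ elements, then
\[
 \#\{e:(\BP^kh)_e<a\}\le C_0\lambda^k|S|\qquad\text{for all }k\ge0.
\]
\end{lemma}
\begin{proof}
Since $F(a)>a$, the left side is always at most $b^k|S|$. It therefore suffices to find one constant $k$ for which it is at most $|S|/2$, and then iterate. By monotonicity we may take $h=-\infty$ on $S$ and $h=a$ elsewhere. Choose $j\ge1$ and then $k>j$ so that
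\[
 2\beta\theta^{j-1}\le\gamma/2,\qquad 4\beta\theta^{k-1}b^j\le\gamma/4 .
\]

A \emph{witness} is a sequence $(e_0,\dots,e_k)$ in which each edge is a child of the previous one and $e_k\in S$. The witnesses cover a subgraph $H$ with at most $(k+2)b^k|S|$ vertices. Given $\eta>0$, take $\delta_0$ small enough that (G2) applies to the components of $H$. We can then delete at most $\eta|V(H)|$ edges so that each component has at most one cycle. A deleted edge occurs in at most $2(k+1)b^k$ witnesses. So for small $\eta$, at most $|S|/4$ witnesses use a deleted edge. Call their first edges \emph{exceptional}.

In a graph whose components have at most one cycle, each edge can be assigned one of its endpoints, its \emph{owner}, so that no vertex owns two edges. Call an oriented edge \emph{forced} if it is owned by its head. Consider a witness with no deleted edge, and let $u$ be the tail of $e_i$, which is also the head of $e_{i+1}$. If $e_{i+1}$ is forced, it is the edge owned by $u$, so it is determined by $e_i$. If $e_i$ is not forced, then $e_i$ is the edge owned by $u$. In that case $e_i$ is determined by $e_{i+1}$, and $e_{i+1}$ is not forced either. There are thus two types of witness.
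\begin{enumerate}
\item[(I)] The edge $e_j$ is forced. Then so are $e_0,\dots,e_{j-1}$, and $e_0$ determines $e_1,\dots,e_j$.
\item[(II)] The edge $e_j$ is not forced. Then $e_k$ determines $e_j,\dots,e_{k-1}$, so there are at most $b^j|S|$ witnesses of this type.
\end{enumerate}

Let $e$ be non-exceptional, and let $n_e$ be the number of type (II) witnesses starting at $e$. In the tree of descendants of $e$, the depth-$k$ nodes with value $-\infty$ are the ends of the witnesses starting at $e$. Those of type (I) all lie below a single node of depth $j$. By \eqref{eq:one},
\[
 (\BP^kh)_e\ge F^k(a)-2\beta\theta^{j-1}-2\beta\theta^{k-1}n_e\ge a+\gamma/2-2\beta\theta^{k-1}n_e .
\]
The right side is below $a$ only if $n_e>\gamma/(4\beta\theta^{k-1})\ge4b^j$. As $\sum_en_e\le b^j|S|$, this happens for at most $|S|/4$ edges. Adding the exceptional edges gives $|S|/2$.
\end{proof}

\section{Local structure of the plus phase}

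\subsection{Bad edges are rare}

Let $\chi_{v,r}(\sigma)$ be the conditional $\pi$-mean of $\sigma_v$ given the spins outside $B(v,r)$. If $B(v,r+1)$ is a tree, then
\begin{equation}\label{eq:chi}
 \chi_{v,r}=\tanh\Big(\sum_{u\sim v}f\big(h^r_{(u,v)}\big)\Big)\le m_r:=\tanh\big(df(F^r(\infty))\big),
\end{equation}
and $m_r\to m_*$ as $r\to\infty$.

\begin{lemma}\label{lem:few}
For every $\delta>0$ there is a constant $r_1$ with $\pi_+(N_{r_1}>\delta n)\le e^{-cn}$.
\end{lemma}
\begin{proof}
If $B(v,r+1)$ is a tree and $v$ is the head of an $r$-bad edge, then $\chi_{v,r}\le m_r':=\tanh(F^{r+1}(\infty)+f(a))$. Hence
\[
 \sum_v\chi_{v,r}\le m_rn-(m_r-m_r')N_r/d+o(n).
\]
Since $\lim m'_r<m_*$, there are $r_1$ and $\eta>0$ such that $N_{r_1}>\delta n$ implies $\sum_v\chi_{v,r_1}\le(m_*-3\eta)n$. In that case either $m<m_*-\eta$ or $\sum_v(\sigma_v-\chi_{v,r_1})\ge\eta n$. The first event is exponentially unlikely under $\pi_+$ by (G4). So is the second, by the Markov property of $\pi$, the bound \eqref{eq:hoeff} and $\pi_+\le2\pi$.
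\end{proof}

\begin{proposition}\label{prop:bad}
We have $\pi_+(N_\ell>0)\le\exp(-n^c)$. Moreover, $\pi_+(e\text{ is $r$-bad})\le\exp(-e^{cr})$ for every edge $e$ and all $C\le r\le\ell$.
\end{proposition}
\begin{proof}
Let $e$ be regular and $r\le\ell$. Under $\pi$, condition on all spins except those at the tails of the descendants of $e$ of depth less than $r+\ell$. This determines $h^\ell_{e'}$ for every depth-$r$ descendant $e'$. The spins down to depth $r$ then follow the Ising measure on $\mathbb T_r$ with leaf fields $h^\ell_{e'}$ and a field $\pm\beta$ at the root. Being $r$-bad is a decreasing event. By monotonicity in the fields and $\pi_+\le2\pi$,
\begin{equation}\label{eq:cond}
 \pi_+\big(e\text{ is $r$-bad, and no depth-$r$ descendant of $e$ is $\ell$-bad}\big)\le2e^{2\beta}p_r .
\end{equation}
Let $N_r^\circ$ be the number of regular $r$-bad edges. Summing over $e$ gives
\begin{equation}\label{eq:up}
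 \pi_+[N_r^\circ]\le Cnp_r+b^r\pi_+[N_\ell].
\end{equation}

Fix $k$ with $4\beta\theta^{k-1}\le\gamma$. By \eqref{eq:one}, an $(r+k)$-bad edge has at least three $r$-bad descendants of depth $k$. One of them is regular by Lemma~\ref{lem:regular}, so $N_{r+k}\le b^kN_r^\circ$. Take $r_1$ from Lemma~\ref{lem:few} with $\delta=\delta_0/C_0$, and let $r_1\le r\le\ell-k$. On the event $N_{r_1}\le\delta n$, Lemma~\ref{lem:erosion} gives $N_{r+k}\le\delta_0n$, and a second application gives $N_\ell\le C\lambda^{\ell-r}N_r^\circ$. Together with \eqref{eq:up},
\[
 \pi_+[N_\ell]\le Cnp_r+C\lambda^{\ell-r}b^r\,\pi_+[N_\ell]+dn\,e^{-cn}.
\]
Take $r=\lfloor c'\ell\rfloor$ with $c'>0$ so small that $C\lambda^{\ell-r}b^r\le1/2$. Lemma~\ref{lem:tree} then gives $\pi_+[N_\ell]\le\exp(-n^c)$.

Finally, an arbitrary $r$-bad edge has a regular $(r-k)$-bad descendant of depth $k$. By \eqref{eq:cond}, this has probability at most $2e^{2\beta}b^kp_{r-k}+\pi_+(N_\ell>0)$, which proves the second claim.
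\end{proof}

\begin{cor}\label{cor:compare}
There is $c_1>0$ such that, for every ball $H=B(u,\rho)$ with $\rho\le c_1\log n$ and every event $\cB$ determined by the spins in $H$,
\[
 C^{-1}\mu_H(\cB)\le\pi_+(\cB)\le C\mu_H(\cB)+\exp(-n^c).
\]
\end{cor}
\begin{proof}
Choose $c_1$ so that $\rho\le\ell$ and $d^{\rho+1}\kappa^\ell\le1$. Condition on the spins outside $\Lambda=B(u,\rho+2\ell)$. By (G1), a breadth-first spanning tree $\mathsf T$ of $B(u,\rho+2\ell+1)$ omits at most one edge of that ball. Removing this edge from the model changes conditional probabilities by a bounded factor. At most $d^{\rho+1}$ branches of $\mathsf T$ hang from $H$. Call a branch \emph{complete} if it contains no endpoint of the omitted edge; all but at most two are complete. Summing out a complete branch attached by the edge $e$ produces the field $f(h^{2\ell}_e)$ at the head of $e$. Any other branch produces a field of absolute value at most $\beta$.

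Let $\mathcal J$ be the event that $\sum_{w\notin\Lambda}\sigma_w\ge|\Lambda|$ and that $h^{2\ell}_e\in[F^\ell(a),F^\ell(\infty)]$ for every complete branch. It is determined by the spins outside $\Lambda$ and is contained in $\Omega^+$. So on $\mathcal J$ the conditional laws under $\pi_+$ and $\pi$ coincide. Since $|\Lambda|=o(n)$, (G4) and Proposition~\ref{prop:bad} give $\pi_+(\mathcal J^c)\le\exp(-n^c)$. On $\mathcal J$ each complete branch has $|h^{2\ell}_e-h_*|\le C\kappa^\ell$. The conditional marginal on $H$ is therefore within a bounded factor of $\mu_H$, and both inequalities follow.
\end{proof}

\subsection{Rough estimates for the dynamics}

\begin{lemma}\label{lem:rough}
\begin{enumerate}
\item[(1)] For all $\Lambda\subseteq V$ and $t\ge0$, $\|P^\Lambda_t\one_{\Omega^+}-\one_{\Omega^+}\|_{L^1(\pi)}\le te^{-cn}$. In particular, the law of $Y_t$ is within $te^{-cn}$ of $\pi_+$.
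\item[(2)] For every $\delta>0$ there is a constant $t_0$ such that $\Pb(m(X_t)>m_*+\delta)\le e^{-cn}$ for each $t\ge t_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The norm in (1) is at most the probability that the stationary chain enters or leaves $\Omega^+$ by time $t$. This is at most $nt\,\pi(|M|\le2)$, and (G4) applies.

For (2), choose $r$ with $m_r\le m_*+\delta/4$. The spin $X_t(v)$ is at most the spin at $v$ of the chain that starts from $\one$ and uses only the clocks in $B(v,r)$. If $B(v,r+1)$ is a tree and $t_0$ is large, the latter spin has mean at most $m_*+\delta/2$. These spins are independent for disjoint balls, so \eqref{eq:hoeff} applies.
\end{proof}

\section{Bootstrap analysis of the disagreement set}\label{sec:bootstrap}

In this section we prove Proposition~\ref{prop:A}. Besides $X_t$ and $Y_t$ we run a third chain $Z_t$, whose initial law is chosen in Section~\ref{sec:proofA}. Let $\cD_t$ be the set of vertices at which the three chains do not all agree.

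\subsection{The influence of a small set}

Let $r$ be a large integer. In this subsection the constants $C$ do not depend on $r$. Put $R_1=C_1r$, $R_2=C_2r$ and $R=R_1+R_2+2$, where the integers $C_1,C_2$ are chosen below. For each $v$ define a core $\mathcal K_v$ and a depth $k_v$ by
\[
 (\mathcal K_v,k_v)=\begin{cases}(\{v\},R_1)&\text{if $B(v,R_1+1)$ is a tree},\\ (B(v,R_1+1),R_2)&\text{otherwise}.\end{cases}
\]
Let $\Lambda_v$ be the set of vertices within distance $k_v$ of $\mathcal K_v$. Let $\chi_v$ be the conditional $\pi$-mean of $\sigma_v$ given the spins outside $\Lambda_v$. Both $\chi_v$ and $P_t^{\Lambda_v}\sigma_v$ depend only on the spins in $B(v,R)$. Finally, let $\cB_u$ be the event that some edge with tail in $B(u,2R)$ is $r$-bad, and put $\delta_1=\delta_0/(db^r)$.

\begin{lemma}\label{lem:influence}
There are $C_1,C_2$ such that the following holds for all large $r$. If $\sigma,\sigma'$ agree outside a set $D$ with $|D|\le\delta_1n$, then
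\[
 \sum_v|\chi_v(\sigma')-\chi_v(\sigma)|\le\frac{|D|}{20}+2d^{R+1}\#\{u\in D:\sigma\in\cB_u\}.
\]
\end{lemma}
\begin{proof}
Resetting one spin of $\sigma'$ changes the left side by at most $2d^{R+1}$. We may therefore assume that $\sigma\notin\cB_u$ for all $u\in D$.

Put $\Delta_k=\sum_e|f(h^k_e(\sigma'))-f(h^k_e(\sigma))|$. The set $S=\{e:h^r_e(\sigma')\ne h^r_e(\sigma)\}$ has at most $db^r|D|\le\delta_0n$ elements, and $\Delta_r\le2\beta|S|$. For $r<k\le R$, let $S_k$ be the set of edges $e$ for which $h^k_e(\sigma')$ and $h^k_e(\sigma)$ differ and at least one of them is below $a$. Since $f'\le\kappa/b$ on $[a,\infty)$ and each edge is a child of $b$ edges,
\[
 \Delta_k\le\kappa\Delta_{k-1}+2\beta|S_k|.
\]

Let $e\in S_k$. Its tail is within distance $k$ of $D$, so its descendants of depth $k-r$ have tails within distance $2R$ of $D$. None of them is $r$-bad for $\sigma$. Hence $h^k_e(\sigma)\ge a$, and so $h^k_e(\sigma')<a$. For the same reason $h^k_e(\sigma')\ge(\BP^{k-r}\underline h)_e$, where $\underline h$ equals $-\infty$ on $S$ and $a$ elsewhere. Lemma~\ref{lem:erosion} now gives $|S_k|\le C_0\lambda^{k-r}|S|$. Fixing $\lambda_1\in(\max\{\kappa,\lambda\},1)$, we obtain
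\begin{equation}\label{eq:Delta}
 \Delta_k\le Cb^r\lambda_1^{k-r}|D|\qquad(r\le k\le R).
\end{equation}

By (G1) and the definition of the core, the vertices at distances $1,\dots,k_v+1$ from $\mathcal K_v$ form disjoint complete trees, one for each edge $e$ entering $\mathcal K_v$. So $\chi_v$ is the mean of $\sigma_v$ in the Ising model on $\mathcal K_v$ with a field $f(h^{k_v}_e)$ at the head of each such $e$. The derivative of this mean in any one field is a covariance of two spins, and is at most $1$ in absolute value. It follows that
\[
 \sum_v|\chi_v(\sigma')-\chi_v(\sigma)|\le\Delta_{R_1}+d^{R_1+2}\Delta_{R_2}.
\]
Choose $C_1$ with $b\lambda_1^{C_1-1}<1$ and $C_2$ with $d^{C_1}b\lambda_1^{C_2-1}<1$. By \eqref{eq:Delta}, the right side is at most $|D|/20$ for large $r$.
\end{proof}

\subsection{Disagreements in bad regions}

With $s$ from Lemma~\ref{lem:hyper} and $c_1$ from Corollary~\ref{cor:compare}, put
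\[
 \Gamma=\sum_{k\ge0}d^k(s^k/k!)^{1/2},\qquad\omega=\max\{300/c_1,\,16\log d\}.
\]
These constants do not depend on $r$. Call a family of events $(\mathcal C_u)_{u\in V}$ \emph{$\rho$-rare} if each $\mathcal C_u$ is determined by the spins in $B(u,2\rho)$ and $\pi_+(\mathcal C_u)\le e^{-\omega\rho}$.

\begin{lemma}\label{lem:step}
Let $\rho$ be an integer with $C\le\rho\le\frac{c_1}3\log n$. For every $\rho$-rare family $(\mathcal C_u)$ there is a $2\rho$-rare family $(\mathcal C'_u)$ such that, for all $t\ge0$,
\[
 \E\,\#\{v\in\cD_{t+s}:Y_{t+s}\in\mathcal C_v\}\le2\Gamma d^{-\rho}\,\E|\cD_t|+\Gamma\,\E\,\#\{u\in\cD_t:Y_t\in\mathcal C_u'\}.
\]
\end{lemma}
\begin{proof}
Put $p=e^{-\omega\rho}$. For each $v$ let $H=B(v,3\rho)$ and $\phi_v=Q^H_s\one_{\mathcal C_v}$. Lemma~\ref{lem:hyper} and Corollary~\ref{cor:compare} give $\mu_H[\phi_v^8]\le\mu_H(\mathcal C_v)^4\le Cp^4$. By Markov's inequality and Corollary~\ref{cor:compare} again, $\pi_+(\phi_v>p^{1/8})\le Cp^3$. The term $\exp(-n^c)$ is absorbed here because $p\ge n^{-C}$. Define
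\[
 \mathcal C_u'=\bigcup_{v\in B(u,\rho)}\{\phi_v>p^{1/8}\}.
\]
This event is determined by $B(u,4\rho)$ and has probability at most $Cd^{\rho+1}p^3\le p^2$. So the family is $2\rho$-rare.

The dynamics on $G$ and on $H$ have the same update rule at distance less than $3\rho$ from $v$. Started from the same state, they agree on $B(v,2\rho)$ at time $s$ unless an active path of length $\rho$ ends in that ball. Hence, for large $\rho$,
\[
 P_s\one_{\mathcal C_v}\le\phi_v+d^{3\rho+1}s^\rho/\rho!\le\phi_v+p .
\]
Now condition on the history up to time $t$. Every vertex of $\cD_{t+s}$ ends an active path that starts in $\cD_t$. By Cauchy--Schwarz, the conditional mean of $\#\{v\in\cD_{t+s}:Y_{t+s}\in\mathcal C_v\}$ is at most
\[
 \sum_{u\in\cD_t}\ \sum_{k\ge0}\ \sum_{\text{paths }(u=v_0,\dots,v_k)}\Big(\frac{s^k}{k!}\Big)^{1/2}\big(P_s\one_{\mathcal C_{v_k}}(Y_t)\big)^{1/2}.
\]
Each $u$ contributes at most $\Gamma$. If $Y_t\notin\mathcal C_u'$, it contributes at most
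\[
 \Gamma(2p^{1/8})^{1/2}+\sum_{k>\rho}d^k(s^k/k!)^{1/2}\le2\Gamma p^{1/16}\le2\Gamma d^{-\rho}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:A}}\label{sec:proofA}

Put $\rho_j=2^{j+1}R$. By Proposition~\ref{prop:bad}, $\pi_+(\cB_u)\le d^{2R+2}\exp(-e^{cr})$, and $R$ is linear in $r$. We can therefore fix a constant $r$ so large that Lemma~\ref{lem:influence} holds, the family $(\cB_u)$ is $\rho_0$-rare, $\rho_0$ is large enough for Lemma~\ref{lem:step}, and
\begin{equation}\label{eq:small}
 6d^{R+1}\sum_{j\ge0}(2\Gamma)^{j+1}d^{-\rho_j}\le\frac14 .
\end{equation}
The blocks $\Lambda_v$ now have bounded size. Fix a constant $T>0$ such that $\|P^{\Lambda_v}_T\sigma_v-\chi_v\|_\infty\le d^{-R-1}/40$ for every $v$.

Let $\cH$ be a decreasing event with $\pi_+(\cH)\ge e^{-c_2n}$, and start $Z$ from $\pi_+(\cdot\mid\cH)$. The constant $c_2>0$ is taken small enough for Steps 1 and 2, and all bounds below are uniform in $\cH$. Put
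\[
 w(t)=\tfrac12\E\big[2M(X_t)-M(Y_t)-M(Z_t)\big].
\]
Since $X_t\ge Y_t$ and $X_t\ge Z_t$, we have $|\cD_t|\le\frac12(2M(X_t)-M(Y_t)-M(Z_t))$. In particular $\E|\cD_t|\le w(t)\le2n$.

\medskip\noindent\textbf{Step 1: the disagreement set is small.}
Let $\delta=\delta_1/2$. By Lemma~\ref{lem:rough} and (G4), the events $m(X_t)>m_*+\delta$ and $m(Y_t)<m_*-\delta$ are exponentially unlikely for each $t\in[t_0,n]$. The law of $Z_t$ is at most $e^{c_2n}$ times that of $Y_t$, so for small $c_2$ the same is true of $m(Z_t)<m_*-\delta$. Thus
\begin{equation}\label{eq:sparse}
 \Pb(|\cD_t|>\delta_1n)\le e^{-cn}\qquad(t_0\le t\le n).
\end{equation}

\medskip\noindent\textbf{Step 2: censoring.}
Let $\Psi=\sum_vP^{\Lambda_v}_T\sigma_v$ and $\psi=P_TM-\Psi$, so that $|\psi|\le2n$. By \eqref{eq:censor}, $\pi[\phi\psi]\le0$ for every increasing $\phi$. By reversibility, the density of $X_t$ with respect to $\pi$ is proportional to $P_t\one_{\{\one\}}$, which is increasing. Hence $\E\psi(X_t)\le0$. The density of $Z_t$ is
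\[
 \frac{P_t\one_{\Omega^+}-P_t\one_{\Omega^+\setminus\cH}}{\pi(\Omega^+\cap\cH)} .
\]
The set $\Omega^+\setminus\cH$ is increasing, so the second term contributes a nonnegative amount to $\E\psi(Z_t)$. For the first term, reversibility and Lemma~\ref{lem:rough}(1) give $|\pi[\psi P_t\one_{\Omega^+}]|\le2n(t+T)e^{-cn}$. For small $c_2$ and $t\le n$ we conclude that $\E\psi(Z_t)\ge-e^{-cn}$. The case $\cH=\Omega$ gives the same bound for $Y_t$. Therefore
\[
 w(t+T)\le\E\big[\Psi(X_t)-\Psi(Y_t)\big]+\tfrac12\E\big[\Psi(Y_t)-\Psi(Z_t)\big]+e^{-cn}.
\]

Only the at most $d^{R+1}|\cD_t|$ vertices within distance $R$ of $\cD_t$ contribute to these differences. By the choice of $T$, replacing $\Psi$ by $\sum_v\chi_v$ changes each difference by at most $|\cD_t|/20$. Apply Lemma~\ref{lem:influence} with $\sigma=Y_t$ and $D=\cD_t$, and use \eqref{eq:sparse}. With $w_0(t)=\E\,\#\{u\in\cD_t:Y_t\in\cB_u\}$, this gives
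\begin{equation}\label{eq:rec}
 w(t+T)\le\tfrac14w(t)+3d^{R+1}w_0(t)+e^{-cn}\qquad(t_0\le t\le n).
\end{equation}

\medskip\noindent\textbf{Step 3: a renewal inequality.}
Let $J=O(\log\log n)$ be the first index with $\rho_J>\frac{c_1}3\log n$. Starting from $\cB^0_u=\cB_u$, Lemma~\ref{lem:step} produces $\rho_j$-rare families $(\cB^j_u)$ for $j\le J$. The quantities $w_j(t)=\E\,\#\{u\in\cD_t:Y_t\in\cB_u^j\}$ satisfy
\[
 w_j(t+s)\le2\Gamma d^{-\rho_j}w(t)+\Gamma w_{j+1}(t)\qquad(j<J).
\]
By the choice of $\omega$ we have $\pi_+(\cB^J_u)\le n^{-100}$, so $w_J(t)\le2n^{-99}$ for $t\le n$ by Lemma~\ref{lem:rough}(1). Also $\Gamma^J=n^{o(1)}$. Substituting in \eqref{eq:rec} gives, for $t_1:=t_0+Js\le t\le n$,
\begin{equation}\label{eq:renewal}
 w(t+T)\le\tfrac14w(t)+6d^{R+1}\sum_{j<J}\Gamma^{j+1}d^{-\rho_j}\,w\big(t-(j+1)s\big)+n^{-98}.
\end{equation}
Let $T'=\max\{T,s\}$. We claim that
\[
 w(t)\le2n\cdot2^{-(t-t_1-T)/T'}+2n^{-98}\qquad(0\le t\le n).
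\]
This is trivial for $t\le t_1+T$. If it holds up to a time $t\ge t_1$, then \eqref{eq:small} and \eqref{eq:renewal} give $w(t+T)\le n\,2^{-(t-t_1-T)/T'}+2n^{-98}$, which implies the claim at time $t+T$. Hence $w(t_*)\le n^{-97}$ at a time $t_*=C\log n$ that does not depend on $\cH$.

\medskip\noindent\textbf{Step 4: the set $\mathscr A$.}
Define the increasing set
\[
 \mathscr A=\big\{x:P_{t_*}M(\one)-P_{t_*}M(x)\le n^{-20}\big\}.
\]
For $x\in\mathscr A$, monotonicity gives $\Pb(X^x_{t_*}\ne X_{t_*})\le n^{-20}/2$. Step 3 with $\cH=\Omega$ gives $\Pb(X_{t_*}\ne Y_{t_*})\le n^{-97}$. Chains that have met stay together, so Lemma~\ref{lem:rough}(1) proves part (1).

If $\pi_+(\mathscr A^c)\ge e^{-c_2n}$, we could take $\cH=\mathscr A^c$ and would get $w(t_*)\ge n^{-20}/2$, a contradiction. So $\pi_+(\mathscr A^c)<e^{-c_2n}$. A single flip changes $\pi$ by a factor of at most $e^{2\beta d}$. The $\delta_*n$-neighborhood of $\mathscr A^c\cap\Omega^+$ therefore has $\pi$-measure at most
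\[
 e^{-c_2n}\,e^{2\beta d\delta_*n}\sum_{i\le\delta_*n}\binom ni,
\]
which is $o(1)$ for small $\delta_*$. If $\delta_*\le m_*/4$, every configuration within $\delta_*n$ of $\Omega\setminus\Omega^+$ has $m\le m_*/2$, and these have $\pi_+$-measure $o(1)$ by (G4). This proves part (2).\qed

\section{Initial analysis from a small bias}\label{sec:bias}

We now prove Proposition~\ref{prop:B}. Fix $\alpha>1$, put $\alpha_1=(1+\alpha)/2$, and choose $\bar m\in(0,\frac12]$ with $\tanh(\alpha y)\ge\alpha_1y$ on $[0,\bar m]$. Let $\beta\ge\alpha/d$ and $\epsilon=K\min\{\beta,d^{-1/2}\}$. We take $K=K_\alpha$ large and then $d_\alpha$ large, so in particular $\beta>\beta_c(d)$ and $\epsilon\le\bar m/2$.

The sum of the spins adjacent to $v$ is $dm+\xi_v$, where $\xi=\mathbf A_\perp\sigma$. By (G3),
\begin{equation}\label{eq:xi}
 \sum_v\xi_v=0,\qquad\sum_v\xi_v^2\le4dn,\qquad\cL M=\sum_v\tanh(\beta dm+\beta\xi_v)-M .
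\end{equation}
We begin with a drift estimate of the kind used in \cite{GSS25,PS26}.

\begin{lemma}\label{lem:drift}
There is a constant $t_2$ such that $\Pb(m(X^x_t)\ge\bar m/2\text{ for all }t_2\le t\le n)\ge1-e^{-cn}$ whenever $m(x)\ge\epsilon$.
\end{lemma}
\begin{proof}
We first show that $\cL m\ge c$ when $\epsilon/2\le m\le\bar m$. Put $y=\beta dm$. We have $m\ge K\beta/2$ or $dm^2\ge K^2/4$.

Suppose $y\le4$. Taylor's formula, \eqref{eq:xi} and $|\tanh''|\le1$ give $\cL m\ge\tanh y-m-2\beta^2d$. Since $\tanh y\ge\alpha_1m$ and $\tanh y\ge y/5$, we have $\tanh y-m\ge(1-\alpha_1^{-1})y/5$. Also
\[
 \beta^2d=\frac{y\beta}m=\frac{y^2}{dm^2}\le y\max\Big\{\frac2K,\frac{16}{K^2}\Big\}.
\]
For large $K$ it follows that $\cL m\ge(1-\alpha_1^{-1})y/10\ge c$.

Suppose $y>4$. Then $dm^2=ym/\beta\ge\min\{2K,K^2/4\}$. By \eqref{eq:xi}, the fraction of vertices with $\xi_v<-dm/2$ is at most $16/(dm^2)\le0.1$. Hence $\cL m\ge0.9\tanh2-0.1-\bar m>0.2$.

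The process $M$ jumps by $\pm2$ at total rate at most $n$. So for small $\vartheta,c>0$, the process $e^{-\vartheta M+cnt}$ is a supermartingale while $m\in[\epsilon/2,\bar m]$. By optional stopping, outside an exponentially unlikely event the chain reaches $\{m\ge\bar m\}$ by a constant time $t_2$. Likewise, each later excursion below $\bar m$ reaches $\bar m/2$ with exponentially small probability. The expected number of excursions before time $n$ is at most $n^2$.
\end{proof}

\begin{lemma}\label{lem:BPbias}
For every $\delta>0$ there is $r$ such that $\sum_v\chi_{v,r}(\sigma)\ge(m_*-\delta)n$ whenever $m(\sigma)\ge\bar m/2$.
\end{lemma}
\begin{proof}
Put $y=\bar m/8$ and choose $\eta=\eta(\alpha)\in(0,y)$ with $(1-2\eta)\tanh(\alpha(y-\eta))-\eta\ge y$. We may assume $d\ge1/\eta$. Let $U_k$ be the set of tails of edges $e$ with $h^k_e(\sigma)<y\beta d$. Since $h^1_{(u,v)}\ge\beta(dm+\xi_u-1)$, every $u\in U_1$ has $\xi_u\le-\bar md/4$. By \eqref{eq:xi}, $|U_1|\le64n/(\bar m^2d)\le\eta n/2$.

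By \eqref{eq:f}, $f(y\beta d)\ge\beta\tanh(y\beta d-\beta)\ge\beta\tanh(\alpha(y-\eta))$. So if $u$ has at most $\eta d$ neighbors in $U_k$, then
\[
 h^{k+1}_{(u,v)}\ge(1-2\eta)d\,f(y\beta d)-\eta d\beta\ge y\beta d\qquad\text{for all }v\sim u,
\]
and $u\notin U_{k+1}$. If $|U_k|\le\eta n/2$, every $u\in U_{k+1}$ thus has $(\mathbf A_\perp\one_{U_k})_u\ge\eta d/2$. By (G3), $|U_{k+1}|\le16|U_k|/(\eta^2d)\le|U_k|/2$. Hence $|U_k|\le2^{-k}n$ for all $k\ge1$.

Choose $j$ with $\tanh(df(F^j(y\beta d)))\ge m_*-\delta/2$, then $k$ with $d^{j+2}2^{-k}\le\delta/8$, and put $r=j+k$. By \eqref{eq:chi}, $\chi_{v,r}\ge m_*-\delta/2$ if $B(v,r+1)$ is a tree and $B(v,j+1)$ misses $U_k$. This covers all but $\delta n/8+o(n)$ vertices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
We use Holley's free energy method \cite{Hol71}. Put $\delta=\delta_*/16$ and take $r$ from Lemma~\ref{lem:BPbias}. Let $\phi$ be a probability density with respect to $\pi$, and let $\Lambda=B(v,r)$. Write $\Cov_\Lambda(\phi,\sigma_v)$ using two conditionally independent copies, and factor the difference of the two values of $\phi$ through their square roots. Cauchy--Schwarz and the Poincar\'e inequality on the bounded set $\Lambda$ give
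\[
 \big|\pi[\phi(\sigma_v-\chi_{v,r})]\big|=\big|\pi[\Cov_\Lambda(\phi,\sigma_v)]\big|\le\big(8\pi[\Var_\Lambda\sqrt\phi]\big)^{1/2}\le C\Big(\sum_{u\in\Lambda}\pi[\Var_u\sqrt\phi]\Big)^{1/2}.
\]
Summing over $v$,
\begin{equation}\label{eq:local}
 \Big|\pi\Big[\phi\Big(M-\sum_v\chi_{v,r}\Big)\Big]\Big|\le C\big(n\,\cE(\sqrt\phi)\big)^{1/2}.
\end{equation}

Let $m(x)\ge\epsilon$ and let $\phi_t$ be the density of $X^x_t$. We have $\frac d{dt}\Ent_\pi\phi_t\le-4\cE(\sqrt{\phi_t})$ and $\Ent_\pi\phi_0\le Cn$. So for any $t_3$, some $t\in[t_3,2t_3]$ has $\cE(\sqrt{\phi_t})\le Cn/t_3$. Take $t_3$ to be a large constant. At this time $t$, Lemmas~\ref{lem:drift} and~\ref{lem:BPbias} and \eqref{eq:local} give $\E m(X^x_t)\ge m_*-3\delta$. By Lemma~\ref{lem:rough} and (G4), $\E m(X_t)\le m_*+2\delta$ and $\E m(Y_t)\ge m_*-\delta$. Both $X^x_t$ and $Y_t$ lie below $X_t$, so
\[
 \E\,\Ham(X^x_t,Y_t)\le4\delta n=\delta_*n/4 .
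\]
Markov's inequality, Lemma~\ref{lem:rough}(1) and Proposition~\ref{prop:A}(2) now give $\Pb(X_t^x\in\mathscr A)\ge1/2$.

Thus, from any state with $m\ge\epsilon$, the chain hits $\mathscr A$ by time $2t_3$ with probability at least $1/2$. By Lemma~\ref{lem:drift}, it again has $m\ge\epsilon$ at time $2t_3$ with probability $1-e^{-cn}$. Repeating this $\lceil21\log_2n\rceil$ times proves the proposition.
\end{proof}

\section{Escape from zero magnetization}\label{sec:escape}

It remains to prove Proposition~\ref{prop:C}. Write $K=K_\alpha$, $U=\{|m|<K\beta\}$, $\eta=(1-1/\alpha)/2$ and $z=\beta^2d\le c_\alpha^2$. We choose $c_\alpha$ so small that
\begin{equation}\label{eq:z}
 z\le1/64,\qquad8z+2K^2z^2\le\min\{\eta,1/4\},\qquad3200z^2\le\eta^2 .
\end{equation}
In particular $2Kz<1$.

\subsection{A two-sided entropy inequality}

As in \cite{BBD25}, we use the fact that the interaction is weak once the top eigenvector of $\mathbf A$ is removed. Put $W=\beta dM^2/(2n)$, and define the probability measure $\nu$ and the number $y_0$ by
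\[
 \nu(\sigma)=\pi(\sigma)e^{y_0-W(\sigma)}\propto\exp\big(\tfrac\beta2\langle\sigma,\mathbf A_\perp\sigma\rangle\big).
\]
By \cite[Theorem~4.1]{Lee24}, a measure $\mu\propto e^{\langle\sigma,\mathbf J\sigma\rangle/2}$ with $\mathbf J$ positive semidefinite and $\|\mathbf J\|<1$ satisfies $\Ent_\mu\phi\le(1-\|\mathbf J\|)^{-1}\sum_v\mu[\Ent_v\phi]$. We apply this with $\mathbf J=\beta(\mathbf A_\perp+2\sqrt d\,I)$, which has norm at most $1/2$. For any law of a single spin, $\Ent(g^2)\le\frac12(\nabla g)^2$ by \cite[Theorem~A.2]{DSC96}. Also $\Ent(e^g)\le\frac18(\nabla g)^2\,\E e^g$, because the variance of $g$ is at most $\frac14(\nabla g)^2$ under every tilted law. Hence
\begin{equation}\label{eq:nu}
 \Ent_\nu(g^2)\le\mathsf D_\nu(g),\qquad\Ent_\nu(e^g)\le\frac14\nu\Big[e^g\sum_v(\nabla_vg)^2\Big].
\end{equation}

The next lemma says that a density supported on $U$ dissipates at a rate at least proportional to the distance of its entropy from the level $y_0$, on either side.

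\begin{lemma}\label{lem:two}
There is $c_3>0$ such that every $g$ that vanishes outside $U$ and has $\pi[g^2]=1$ satisfies
\[
 \cE(g)\ge c_3\big(1+|\Ent_\pi(g^2)-y_0|\big).
\]
\end{lemma}
\begin{proof}
Write $\langle\psi\rangle=\pi[g^2\psi]$, $\mathsf x=\langle M^2\rangle/n$ and $\mathsf D=\mathsf D_\pi(g)$. Let $\tilde g=ge^{(W-y_0)/2}$, so that $\tilde g^2\nu=g^2\pi$. Then
\begin{equation}\label{eq:identity}
 \Ent_\nu(\tilde g^2)=\Ent_\pi(g^2)-y_0+\beta d\,\mathsf x/2 .
\end{equation}

\noindent\textbf{Step 1: entropy relative to $\nu$.}
We have
\[
 \mathsf D_\nu(\tilde g)=\sum_v\pi\Big[\big(e^{\nabla_vW/2}\nabla_vg+(e^{\nabla_vW/2}-1)g\big)^2\Big].
\]
A term vanishes unless $\sigma$ or $\sigma^v$ lies in $U$. In that case $|\nabla_vW|\le2\beta d(|M|+1)/n\le1$, and the square is at most $6(\nabla_vg)^2+g^2(\nabla_vW)^2$. By \eqref{eq:nu},
\begin{equation}\label{eq:entnu}
 0\le\Ent_\nu(\tilde g^2)\le6\mathsf D+8(\beta d)^2\mathsf x+1 .
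\end{equation}
By \eqref{eq:identity} and \eqref{eq:entnu}, the lemma will follow once we show that $1+\mathsf x\le C\mathsf D$.

\medskip\noindent\textbf{Step 2: the fluctuating part of the drift.}
Let $\Xi=\sum_v\tanh(\beta\xi_v)$. This function is odd in $\sigma$, so $\nu[\Xi]=0$. Each row of $\mathbf A_\perp$ has squared norm at most $d$, and $\mathbf A_\perp\one=0$. Taylor's formula and $\sech^2=1-\tanh^2$ therefore give
\[
 \big|\nabla_u\Xi-2\beta\sigma_u\big(\mathbf A_\perp\tanh^2(\beta\xi)\big)_u\big|\le2z .
\]
Since $\|\tanh^2(\beta\xi)\|_2\le\|\beta\xi\|_2\le2\sqrt{zn}$, (G3) yields $\sum_u(\nabla_u\Xi)^2\le100z^2n$. Herbst's argument applied to the second inequality in \eqref{eq:nu} gives $\nu[e^{t\Xi}]\le e^{25z^2nt^2}$ for all real $t$. Hence $\nu[e^{\Xi^2/(200z^2n)}]\le\sqrt2$, and the variational formula for entropy gives
\begin{equation}\label{eq:Xi}
 \langle\Xi^2\rangle\le200z^2n\big(\Ent_\nu(\tilde g^2)+1\big).
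\end{equation}

\noindent\textbf{Step 3: instability of zero magnetization.}
On $U$, \eqref{eq:xi} and \eqref{eq:z} give
\[
 \frac1n\sum_v\big(\beta d|m|+\beta|\xi_v|\big)^2\le2K^2z^2+8z\le\min\{\eta,1/4\}.
\]
By the mean value theorem and $\sech^2y\ge1-y^2$,
\[
 M\cL M\ge\big((1-\eta)\beta d-1\big)M^2+M\Xi\ge\eta\beta dM^2+M\Xi .
\]
The flip rates $\mathsf c_v=\frac12(1-\sigma_v\tanh(\beta dm+\beta\xi_v))$ sum to at least $n/4$ on $U$. Consequently, on $U$,
\[
 \cL(M^2)=2M\cL M+4\sum_v\mathsf c_v\ge\eta\beta dM^2+n-\frac{\Xi^2}{\eta\beta d}.
\]
On the other hand, $|\nabla_v(M^2)|\le4(|M|+1)$. Reversibility and Cauchy--Schwarz give
\[
 \langle\cL(M^2)\rangle=-\cE(g^2,M^2)\le\sum_v\pi\big[\mathsf c_v\,|g|\,|\nabla_vg|\,|\nabla_v(M^2)|\big]\le6n\sqrt{\mathsf D(1+\mathsf x)} .
\]
Combining these two bounds with \eqref{eq:entnu} and \eqref{eq:Xi},
\[
 \eta\beta d\,\mathsf x+1\le6\sqrt{\mathsf D(1+\mathsf x)}+\frac{200z^2}{\eta\beta d}\big(6\mathsf D+8(\beta d)^2\mathsf x+2\big).
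\]
By \eqref{eq:z} and $\beta d\ge1$, the last term is at most $\mathsf D+\frac12(\eta\beta d\,\mathsf x+1)$. So $\frac\eta2(1+\mathsf x)\le6\sqrt{\mathsf D(1+\mathsf x)}+\mathsf D$, which gives $1+\mathsf x\le C\mathsf D$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:C}}

We run Gross's hypercontractivity computation \cite{Gro75} with an exponent that first rises and then falls. Let $x\in U$, let $\tau$ be the exit time from $U$, and put
\[
 \phi_t(\sigma)=\Pb(X^x_t=\sigma,\ \tau>t)/\pi(\sigma).
\]
Then $\phi_t$ vanishes outside $U$, and $\partial_t\phi_t=\cL\phi_t$ on $U$. For a continuous, piecewise smooth exponent $p=p(t)>1$, let $\mathcal N(t)=\log\|\phi_t\|_{L^p(\pi)}$ and $g=\phi_t^{p/2}/\pi[\phi_t^p]^{1/2}$. Differentiating, and using the standard bound $\cE(\phi,\phi^{p-1})\ge\frac{4(p-1)}{p^2}\cE(\phi^{p/2})$ for reversible chains, we get
\[
 \mathcal N'\le\frac{p'}{p^2}\Ent_\pi(g^2)-\frac{4(p-1)}{p^2}\cE(g).
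\]
If $|p'|\le4c_3(p-1)$, Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:gross}
 \mathcal N'\le\frac{p'}{p^2}\,y_0-\frac{4c_3(p-1)}{p^2}.
\end{equation}

Start from $p(0)=1+1/n$, so that $\mathcal N(0)\le\frac1n\log\frac1{\pi(x)}\le C$. Let $p-1$ grow at exponential rate $4c_3$ until $p=2$. Hold $p=2$ for a time $t'$. Then let $p-1$ decay at the same rate back to $1/n$. The total time is $t=t'+(\log n)/(2c_3)$. The first term of \eqref{eq:gross} integrates to zero, because $p$ returns to its initial value. The second is nonpositive, and equals $-c_3$ while $p=2$. Therefore
\[
 \Pb(\tau>t)=\|\phi_t\|_{L^1(\pi)}\le e^{\mathcal N(t)}\le Ce^{-c_3t'}.
\]
Taking $t'=(21/c_3)\log n$ completes the proof.\qed

\subsection*{Statement on AI usage}
This paper was written by an AI system.

\end{document}
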